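\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ssm}{\smallsetminus}

\begin{document}

\title{Bridge number and Heegaard genus are computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that computes the bridge number of an arbitrary link in the
$3$-sphere. More precisely, given a link and an integer $m$, it produces a finite list of
$2m$-plats that contains every $m$-bridge sphere of the link, up to homeomorphism. The same
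method computes the tunnel number of any link and the Heegaard genus of toroidal
$3$-manifolds. As a corollary, using Li's algorithm in the atoroidal case, we conclude that
the Heegaard genus of every closed orientable $3$-manifold is computable.
\end{abstract}

\maketitle

\section{Introduction}

Every $m$-bridge sphere $\Sigma$ for a link $L \subset S^3$ can be displayed as the
horizontal sphere of a $2m$-plat projection. Johnson and Moriah~\cite{JM} calculated the
distance of $\Sigma$ when the plat is highly twisted. If such a plat is tall enough, their
formula and a theorem of Tomova~\cite{Tomova} show that $m$ is the bridge number and that
$\Sigma$ is the only minimal bridge sphere. They proposed this as a step towards classifying
links by plats, and for sufficiently twisted plats such a classification has since been
obtained by Lazarovich, Moriah, Pinsky and Purcell~\cite{LMPP}. These results need a special
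diagram. Here we find the bridge number, and all the bridge spheres, from any diagram of any
link.

\begin{definition}
Bridge spheres $\Sigma$ for $L$ and $\Sigma'$ for $L'$ are \emph{equivalent} if an
orientation preserving homeomorphism of $S^3$ takes $(L,\Sigma)$ to $(L',\Sigma')$.
\end{definition}

We prove the following:

\begin{theorem}\label{links}
There is an algorithm that takes a diagram of a link $L \subset S^3$ and an integer $m$, and
returns a finite, possibly empty, list of $2m$-plats representing $L$, such that every
$m$-bridge sphere for $L$ is equivalent to the bridge sphere of a plat on the list. In
particular, the bridge number of $L$ is computable.
\end{theorem}

\begin{theorem}\label{genus}
There are algorithms that compute the Heegaard genus of any closed orientable $3$-manifold
and the tunnel number of any link in $S^3$.
\end{theorem}

The earlier algorithms known to us restrict the essential tori in the manifold. Coward
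computed the bridge number of hyperbolic knots~\cite{Coward}. Heegaard genus was computed by
Johannson for simple Haken manifolds, as part of his work on finiteness of Heegaard
splittings~\cite{Johannson}, by Lackenby for simple manifolds with
boundary~\cite{Lackenby-genus}, and by Li for closed atoroidal manifolds~\cite{Li}. For
non-Haken hyperbolic manifolds, Colding, Gabai and Ketover list the irreducible splittings
without repetition~\cite{CGK}. In all these cases there are finitely many isotopy classes of
surfaces of each genus.

In contrast, a toroidal link can have infinitely many $3$-bridge spheres up to isotopy
(Jang~\cite{Jang}), and a toroidal manifold can have infinitely many Heegaard surfaces of one
genus (see Bachman and Derby-Talbot~\cite{BDT}). So no bound relative to a fixed
triangulation is possible. We bound the pair formed by the manifold and the surface instead.

Call a compact, connected, orientable, irreducible $3$-manifold $N$ \emph{admissible} if
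either $\partial N$ is a non-empty union of incompressible tori, or $N$ is closed, contains
an essential torus and is not a torus bundle. Splitting surfaces, defined in
Section~\ref{splittings}, include both Heegaard surfaces and bridge spheres.

\begin{theorem}\label{main}
Given a triangulated admissible manifold $N$, a possibly empty system of essential curves
$\gamma \subset \partial N$ and an integer $\chi$, one can compute a number $n$ with the
following property. Every splitting surface for $N$ with boundary $\gamma$ and Euler
characteristic $\chi$ is a subcomplex of some triangulation of $N$ with at most $n$
tetrahedra.
\end{theorem}

Theorem~\ref{links} implies that each link has only finitely many $m$-bridge positions up to
equivalence, which is the fixed-level bridge finiteness conjecture of
Ozawa~\cite[Conjecture 5.1]{Ozawa}. Our lists may contain repetitions, and we do not know how
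to remove them. This suggests:

\begin{conjecture}
There is an algorithm that decides whether two plats define equivalent bridge spheres.
\end{conjecture}

The proof uses several familiar ideas. Labelling the positions of a surface by the side on
which it compresses goes back to Rubinstein and Scharlemann~\cite{RS}, and we use it in the
manner of~\cite{Bachman, BSS}. The resulting normal form is a weak version of the almost
normal surfaces of Rubinstein and Stocking~\cite{Stocking}, and we control it with the
combinatorial area of Casson and Lackenby~\cite{Lackenby-surgery}. Active blocks appear in
Schultens~\cite{Schultens-graph}, and counting parallel arcs is a standard tool in Dehn
surgery, see Rieck~\cite{Rieck}.

The paper is organized as follows. In Section~\ref{splittings} we replace the splitting
surface by a system of incompressible and strongly irreducible surfaces.
Section~\ref{weight} contains a lemma on positioning a surface with respect to a
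$1$-manifold. In Section~\ref{tori} we bound the curves in which the system meets the JSJ
tori. In Section~\ref{normal} we show that inside each JSJ piece all but a bounded part of
the system runs parallel to the boundary, and in Section~\ref{untwisting} we account for that
parallel part. The three theorems are proved in Section~\ref{algorithms}.

\section{Splitting surfaces}\label{splittings}

\begin{definition}
A \emph{splitting surface} for $N$ is a connected, two-sided, properly embedded surface
$\Sigma$, with $\partial \Sigma$ essential in $\partial N$, such that $N$ is obtained from
$\Sigma \times [-1,1]$ by attaching $2$-handles along $\Sigma \times \{\pm 1\}$ and capping
off spheres with $3$-handles.
\end{definition}

These are the Heegaard surfaces of Casson and Gordon~\cite{CG}. The closed ones are Heegaard
surfaces in the usual sense. In a link exterior, the bridge spheres are exactly the planar
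splitting surfaces that have meridional boundary and meet every boundary torus.

A compressing disk is \emph{lower} or \emph{upper} according to the side on which it lies. A
splitting surface is \emph{strongly irreducible} if it has both lower and upper disks, and
every lower disk meets every upper disk.

From now on we fix $N$, $\gamma$ and $\chi$ as in Theorem~\ref{main}. A quantity is
\emph{bounded} if it is at most a number that can be computed from these data. A slope or a
curve system on a fixed torus is bounded if it can be isotoped to have bounded length in a
fixed cell structure. A pair consisting of a manifold and a surface is bounded if it has a
triangulation with boundedly many simplices. We will choose some auxiliary objects that
depend only on $N$: the JSJ tori, Seifert fibrations, a few essential surfaces and some cell
structures. Each can be found by exhaustive search, because the properties required of it are
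decidable~\cite{JT, Matveev}.

The next lemma is the untelescoping theorem of Scharlemann and Thompson~\cite{ST}, which
rests on~\cite{CG}. It rearranges handles in the interior of $N$, so it is not affected by
$\partial \Sigma$.

\begin{lemma}\label{untelescope}
An unstabilized splitting surface $\Sigma$ is the amalgamation of a properly embedded surface
$S = \FF \sqcup \HH$ with the following properties:
\begin{enumerate}
\item $\FF$ is incompressible and has no sphere or disk components.
\item Each component $H$ of $\HH$ is a strongly irreducible splitting surface for a component
$N_H$ of $N$ cut along $\FF$. Distinct components of $\HH$ lie in distinct $N_H$, and the
remaining pieces are products.
\item The number of components of $S$ and their Euler characteristics are bounded, and
$\partial S$ consists of boundedly many parallel copies of $\gamma$.
\end{enumerate}
\end{lemma}

For (3), note that each level is obtained from $\Sigma$ by compressions, and that the number
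of levels is controlled by the number of handles.

\begin{lemma}\label{amalgamate}
If the pair $(N,S)$ is bounded then so is $(N,\Sigma)$.
\end{lemma}

\begin{proof}
The system $S$, with its sides labelled, determines its amalgamation up to
isotopy~\cite[Section 3]{Lackenby-genus}. From a triangulation of $(N,S)$ one can search for
handle structures on the compression bodies and build a triangulation of $(N,\Sigma)$. Only
finitely many triangulations have a given size, so the largest output is computable.
\end{proof}

We move a component $H$ of $\HH$ only by isotopies of $N_H$, or by isotopies of the whole
system. Its compressing disks are taken in $N_H$. This is no restriction, since $\FF$ is
incompressible.

We often use the following operation. Suppose a disk meets a surface only in its boundary,
and that this curve is inessential in the surface. Compress along the disk and discard the
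sphere that is produced. In an irreducible manifold, the result is isotopic to the original
surface relative to its boundary. We call this \emph{removing} the curve.

\section{Disks and weight}\label{weight}

Let $Y$ be an irreducible $3$-manifold, and let $F \subset Y$ be a two-sided properly
embedded surface with no component inside a ball.

\begin{definition}
The \emph{disk graph} $\DD(F)$ has a vertex for each isotopy class of compressing disks for
$F$, and an edge for each pair of disjoint disks. We call $F$ \emph{split} if $\DD(F)$ has at
least two components.
\end{definition}

Let $K \subset Y$ be a properly embedded $1$-manifold that misses $\partial F$. A
\emph{position} of $F$ is an embedding $P$ that is transverse to $K$ and isotopic to the
inclusion relative to $\partial F$. We consider positions up to isotopy through such
embeddings. The \emph{weight} of $P$ is $|P \cap K|$, and we write $P^\circ = P \ssm K$.

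A \emph{bridge disk} for $P$ is a disk bounded by an arc in $P$ and an arc in $K$, with
interior disjoint from both. The frontier of its neighborhood is a compressing disk for
$P^\circ$ in $Y \ssm K$, and we regard the bridge disk as that vertex of $\DD(P^\circ)$. Two
bridge disks \emph{cancel} if they meet in exactly one point, which lies in $P \cap K$. Let
$\DD^+(P^\circ)$ be $\DD(P^\circ)$ with an added edge for each cancelling pair.

\begin{lemma}\label{peak}
If $F$ is split then it has a position $P$ for which $\DD^+(P^\circ)$ has at least two
components. If some position of weight $w_0$ has two compressing disks that miss $K$ and lie
in different components of $\DD(F)$, then $P$ can be chosen with weight at most $w_0$.
\end{lemma}

\begin{proof}
Form a graph whose vertices are the positions of $F$ together with the components of
$\DD(F)$. We call the latter \emph{ends}. Let $D$ be a compressing disk for $P^\circ$. If
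$\partial D$ is essential in $F$, let $v(D)$ be the end containing $D$. Otherwise, let $v(D)$
be the position obtained by removing $\partial D$, which has smaller weight than $P$. In both
cases join $P$ to $v(D)$ by an edge.

This graph is connected. Indeed, a generic isotopy changes the position only by moves across
bridge disks and their inverses, and any compressing disk can be shrunk until it misses $K$.
Among the paths that join two distinct ends, choose one whose largest weight $w$ is minimal,
and then with as few positions of weight $w$ as possible. In the situation of the second
statement, $w \leq w_0$. Let $P$ be a position of weight $w$ on the path. Its neighbors on
the path are $v(D)$ and $v(D')$ for some disks $D$ and $D'$.

Suppose that $E$ and $E'$ are adjacent in $\DD^+(P^\circ)$. We claim that $v(E)$ and $v(E')$
are equal, or are joined by a path whose positions all have weight less than $w$. If $E$ and
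$E'$ cancel then $v(E) = v(E')$. Otherwise they are disjoint, and there are three cases. If
both boundaries are essential in $F$ then again $v(E) = v(E')$. If only $\partial E$ is
essential then $E$ is still a compressing disk for the position $v(E')$, so $v(E')$ is
adjacent to $v(E)$. If neither is essential then removing both curves gives a position that
is equal or adjacent to each of $v(E)$ and $v(E')$. This proves the claim.

So if $D$ and $D'$ were in the same component of $\DD^+(P^\circ)$, we could reroute our path
around $P$ using only positions of smaller weight. This contradicts the choice of the path.
\end{proof}

\section{Cutting along tori}\label{tori}

If $N$ is a closed Seifert fibered space, let $T$ be one essential vertical torus. Otherwise
let $T$ be the union of the JSJ tori. The components of $N$ cut along $T$ are the
\emph{blocks}. If $T$ is empty there is nothing to do before Corollary~\ref{blocks}, so
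assume that it is not. Since $N$ is not a torus bundle, geometrization shows that each block
is hyperbolic, or is Seifert fibered over a hyperbolic orbifold, or is a copy of the twisted
$I$-bundle $Q$ over the Klein bottle. Recall that $Q$ has two Seifert fibrations. We write
$\Delta$ for the intersection number of two slopes.

An annulus in a block is \emph{trivial} if it is parallel into $T$. Isotope $\FF$ to meet $T$
minimally. Then $\FF \cap T$ consists of essential curves, and $\FF$ meets each block in an
incompressible surface with no trivial annuli.

\begin{definition}
A component $H$ of $\HH$ is \emph{balanced} if every curve of $H \cap T$ is essential in $T$,
and $H$ has both a lower and an upper disk disjoint from $T$.
\end{definition}

These two disks intersect, so they lie in the same block, which we call \emph{active} for
$H$. In any other block $X$ the surface $H \cap X$ is incompressible, because a compressing
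disk there would miss both of them.

\begin{lemma}\label{balanced}
Each $H$ can be isotoped to be balanced. If $H$ is balanced and has as few curves in $T$ as
possible, then it meets no block in a trivial annulus.
\end{lemma}

\begin{proof}
First consider positions of $H$ that meet $T$ only in essential curves, up to isotopy
preserving $T$. A trivial annulus of $H$ cuts a solid torus off its block. This solid torus
misses $\FF$, since $\FF$ has no trivial annuli. Pushing it across $T$, along with whatever
it contains, lowers $|H \cap T|$ and preserves every compressing disk that misses $T$. This
proves the second statement.

Call such a push \emph{innermost} if the solid torus contains no other part of $H$. Two
different innermost pushes use annuli of $T$ with disjoint interiors, or the same annulus
from opposite sides. If the annuli are disjoint, the pushes commute. If they share exactly
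one curve, the results are isotopic. If they share both curves, then $H$ is a torus or a
block is a solid torus, and neither is possible. It follows, by induction on $|H \cap T|$,
that every sequence of innermost pushes that cannot be continued ends at the same position.
We call this the \emph{reduced form}.

Now take a generic isotopy of $H$ in $N_H$, from a position in which some lower disk misses
$T$ to one in which some upper disk misses $T$. Call a transverse position \emph{clean} if
every curve of $H \cap T$ that is inessential in $T$ is also inessential in $H$. We define
the reduced form of a clean position by first removing all such curves.

The reduced form does not change when we pass a tangency between two clean positions. This is
clear for a center, and for a saddle among inessential curves. Any other saddle involves one
inessential curve and two essential ones. If the essential curves occur on opposite sides of
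the tangency, nothing changes once the inessential curve is removed. If they occur on the
same side, they then cobound a trivial annulus, and the two positions differ by an innermost
push.

In a position that is not clean, take a curve that is innermost in $T$ among those that are
inessential in $T$ and essential in $H$. It bounds a lower or an upper disk, and we label the
position accordingly. Curves that come from the same position or from consecutive positions
are disjoint in $H$. By strong irreducibility, the label is well defined and consecutive
labels agree. For the same reason a label at the start must be lower, and one at the end must
be upper. Hence there is a non-empty interval of clean positions that begins at the start or
just after a lower label, and stops at the end or just before an upper label.

The first position in this interval has a lower disk that misses $T$, once inessential curves
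are removed: this is either the original disk or a disk in a parallel copy of $T$. Likewise
the last position has an upper disk that misses $T$. Both disks survive in the common reduced
form, which is therefore balanced.
\end{proof}

From now on each $H$ is balanced, with as few curves in $T$ as possible.

\begin{lemma}\label{number}
The number of curves in $S \cap T$ is bounded, unless $N$ is closed and these curves are
fibers of a Seifert fibration of $N$.
\end{lemma}

\begin{proof}
No component of $S$ cut along $T$ is a disk. So only boundedly many components are not
annuli, and these have boundedly many boundary curves. Also, only boundedly many annuli meet
$\partial N$. Each remaining annulus is essential in its block, hence vertical in a Seifert
fibration of the block. If two of them share a curve then the fibrations match across $T$.
This cannot happen along a JSJ torus.
\end{proof}

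Let $X$ be a block, and let $F$ be $\FF \cap X$ or $H \cap X$. A \emph{boundary disk} for $F$
is a disk $D$, with interior disjoint from $F$ and $\FF$, that is bounded by an arc in $F$
and an arc crossing an annulus $b$ of $T \ssm (F \cup \FF)$. The frontier of a neighborhood
of $D \cup b$ is a disk on the same side as $D$. It is a compressing disk, because $F$ has no
trivial annuli. We call it the \emph{double} of $D$. In particular, an incompressible $F$ has
no boundary disks.

Say that $F$ is \emph{tight} if it is incompressible, or if $X$ is active and no lower
compressing or boundary disk is disjoint from an upper one.

\begin{lemma}\label{slopes}
Let $F \subset X$ be a tight surface with no trivial annuli, with bounded Euler
characteristic, with boundedly many boundary curves, and with bounded boundary in
$\partial N$. Suppose that $F$ has slope $\alpha$ on a torus $T_1 \subset \partial X$ that
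comes from $T$.
\begin{enumerate}
\item If $X$ is hyperbolic then $\alpha$ is bounded.
\item If $X$ fibers over a hyperbolic orbifold, with fiber $f$, then $\Delta(\alpha,f)$ is
bounded.
\item If $X = Q$ and $F$ is incompressible then $\alpha$ is one of the two fiber slopes.
\end{enumerate}
\end{lemma}

\begin{proof}
In (3) the components of $F$ with boundary are essential annuli, and the claim follows.

In case (2), let $G$ be an essential vertical annulus that meets $T_1$. In case (1), there
are two essential surfaces in $X$ with different slopes on $T_1$. To see this, fill the other
cusps so that the result is hyperbolic, apply Culler and Shalen~\cite{CS}, and make the two
surfaces meet the filling cores minimally. Let $G$ be either one. In both cases it is enough
to bound $|\partial F \cap \partial G \cap T_1|$. We make all boundary curves straight in
flat metrics on the tori, and remove the inessential circles of $G \cap \FF$.

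We first isotope $F$, fixing its boundary, so that no arc of $F \cap G$ is parallel in $G$
into $T$. Call a position of $F$ \emph{bad} if $F \cap G$ contains such an arc, or a circle
that is inessential in $G$ and essential in $F$. An outermost such arc gives a boundary disk,
since the boundary curves are straight, and an innermost such circle gives a compressing
disk. So an incompressible $F$ has no bad positions. If $X$ is active, take a generic isotopy
from a position in which a lower disk misses $G$ to one in which an upper disk misses $G$.
The disks that arise in the same position or in consecutive positions can be made disjoint,
by using parallel copies of $G$. If every transverse position were bad, tightness would force
all these disks to be lower, and also to be upper. So some position is not bad.

In that position, every arc of $F \cap G$ is essential in $G$, except for boundedly many with
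their ends in $\partial N$. Since $G$ is essential, an essential arc of $G$ is not homotopic
into $\partial X$, so it is essential in $F$ as well. Orient those that meet $T_1$ so that
they start there. They fall into boundedly many oriented parallelism classes in $F$, and
likewise in $G$. If there are too many of them, then two arcs $a$ and $a'$ are parallel in
both surfaces.

The two rectangles between $a$ and $a'$ form a singular annulus. One of its boundary curves
is a loop $\omega \subset T_1$ made of a segment of $\partial F$ and a segment of
$\partial G$. These segments are straight, non-degenerate and not parallel, so $\omega$ is
not a multiple of the slope of $G$, and in particular it is non-trivial. On the other hand,
$\omega$ stabilizes the two distinct boundary planes of the universal cover of $X$ that are
joined by a lift of $a$. This is impossible in a hyperbolic block. In case (2) it forces
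$\omega$ to be a multiple of $f$, which is the slope of $G$. Either way we have a
contradiction.
\end{proof}

\begin{lemma}\label{loose}
Let $X$ be active for $H$ and suppose that $F = H \cap X$ is not tight. Then some torus $T_1$
meets $S$ in exactly two curves, both in $H$. Let $\alpha$ be their slope. Isotoping $H$
across two boundary disks gives a balanced position that meets $T_1$ in two curves of a slope
$\beta$ with $\Delta(\alpha,\beta) = 1$. The surface $F_0 \subset X$ obtained from $F$ by the
two boundary compressions is incompressible and has no trivial annuli.
\end{lemma}

\begin{proof}
Let $D_-$ and $D_+$ be disjoint disks on opposite sides. If one of them were a compressing
disk, it would miss the other disk or its double, contrary to strong irreducibility. So both
are boundary disks. Their doubles must meet, so their annuli $b_-$ and $b_+$ share a curve in
some torus $T_1$.

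Let $X_0$ be $X$ minus a regular neighborhood of $T_1 \cup D_- \cup D_+$. Isotoping $H$
across the two disks is the same as moving $T_1$ to the frontier of that neighborhood. Both
doubles lie inside the neighborhood, so they miss the new torus.

If $b_-$ and $b_+$ share only one curve, then three parallel curves are banded into one
essential curve. We obtain a balanced position with fewer curves, which is a contradiction.
So $b_- \cup b_+ = T_1$, and the two curves are banded into two curves that each cross
$\alpha$ once. The new position is balanced and has the same number of curves as the old one.

A compressing disk for $F_0 = H \cap X_0$ would miss both doubles, so there is none. A
trivial annulus of $F_0$ would be a trivial annulus of the old or the new position, and
Lemma~\ref{balanced} excludes both.
\end{proof}

\begin{lemma}\label{curves}
If $N$ is not a closed Seifert fibered space then $S \cap T$ is bounded. If it is, then $S$
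can be isotoped, keeping each $H$ balanced, so that it meets some Seifert fiber
$\varphi \subset T$ in boundedly many points and $\FF \ssm \varphi$ is incompressible in
$N \ssm \varphi$.
\end{lemma}

\begin{proof}
Suppose first that $T$ is the JSJ system. By Lemma~\ref{number} it remains to bound the
slopes, and we do so for $\FF$ and for each $H$ separately. If the active block of $H$ is a
copy of $Q$, call its boundary \emph{exceptional}. If the active block is not a copy of $Q$
and $H$ is not tight there, call the torus of Lemma~\ref{loose} exceptional. So $H$ has at
most one exceptional torus, and $\FF$ has none.

On any other torus Lemma~\ref{slopes} applies from both sides, with $F_0$ in place of $F$ if
necessary. Conclusions (1) and (3) bound the slope directly. If (2) applies on both sides
then the slope has bounded intersection with two different fibers, so again it is bounded.

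Now let $T_1$ be exceptional, with slope $\alpha$. Let $X$ be the active block, and let $X'$
be the block across $T_1$. Put $F' = H \cap X'$ if $X' \neq X$, and $F' = F_0$ if $X' = X$.
This surface is incompressible, so Lemma~\ref{slopes} bounds $\alpha$ unless $X'$ fibers over
a hyperbolic orbifold and $\alpha$ is not its fiber $f'$. In the remaining case $F'$ has a
horizontal component, whose degree $d$ over the base is bounded. In fixed coordinates given
by a section and the fiber, its boundary classes on the tori of $\partial X'$ are $(d,q_i)$,
and $\sum q_i$ is a fixed multiple of $d$. So if all but one of the boundary slopes of $F'$
are bounded, then so is the last.

This settles the case $X' \neq X$. If $X' = X$ then there are two slopes in question, namely
$\alpha$ and $\beta$, on the two sides of $T_1$. They have bounded intersection with two
different fibers $f'$ and $f$. If both were very long they would be nearly parallel to $f'$
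and $f$ respectively, and $\Delta(\alpha,\beta)$ would be large. Since
$\Delta(\alpha,\beta) = 1$, one of them is bounded, and hence so is the other.

Finally, let $N$ be closed and Seifert fibered. If the curves of $S \cap T$ are fibers of
some fibration of $N$, or if there are no curves, take $\varphi$ disjoint from $S$. Otherwise
their number is bounded. If some block has a hyperbolic base, then Lemma~\ref{slopes}(2)
bounds their intersection with the fiber. Here, if $H$ is active but not tight in such a
block, we first move it to the new position of Lemma~\ref{loose}. If both blocks are copies
of $Q$, then each surface is incompressible in at least one of them, and
Lemma~\ref{slopes}(3) applies. In every case each component of $\FF$ either misses $\varphi$
or is horizontal, so it is incompressible in $N \ssm \varphi$.
\end{proof}

If $N$ is closed and Seifert fibered, we now forget $T$ and take the exterior of $\varphi$ as
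the only block. Each $H$ has a lower and an upper disk that miss $\varphi$, and they lie in
different components of $\DD(H)$. By Lemma~\ref{peak} with $Y = N_H$ and $K = \varphi \cap Y$,
we can make $H \ssm \varphi$ split without increasing $|H \cap \varphi|$. In the other cases
$H \cap X$ is split when $X$ is active, and incompressible when it is not. We have proved:

\begin{corollary}\label{blocks}
In each block $X$, the boundary of $S \cap X$ is bounded, and
$S \cap X = I \sqcup F_1 \sqcup \dots \sqcup F_k$ with $k$ bounded and $I$ incompressible.
Each $F_j$ is split in a union $Y_j$ of components of $X$ cut along $I$, and the $Y_j$ are
disjoint.
\end{corollary}

\section{Normal pieces}\label{normal}

We now work in one block $X$, and all isotopies fix $\partial X$. We divide $X$ into balls,
called \emph{cells}, along polygonal \emph{faces}. The faces meet along a system $K$ of
properly embedded arcs, the \emph{edges}. The intersections of the cells with $\partial X$
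are called \emph{boundary faces}, and are not counted among the faces. Each edge of each cell
has a dihedral angle in $(0,\pi)$, and these angles sum to $2\pi$ around each edge of $K$.

If $X$ is hyperbolic, we truncate the Epstein--Penner decomposition~\cite{EP} into convex
ideal polyhedra.

If $X$ is Seifert fibered, cut its base orbifold along arcs into disks of two kinds: those
with no cone point and at most three cut sides, and those with one cone point and one cut
side. (For $Q$ we use the fibration over a disk.) The arcs lift to vertical annuli, which cut
$X$ into solid tori. Since $X$ has boundary, it contains a horizontal surface $\Phi$, and we
may assume that $\Phi$ meets these annuli in spanning arcs and the solid tori in meridian
disks. The annuli and $\Phi$ cut $X$ into prisms, which are our cells. Four prisms meet along
each edge, and we give every dihedral angle the value $\pi/2$.

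An arc in a face is \emph{returning} if both its ends lie on the same side of that face, and
this side is an edge. A disk in a cell is \emph{peripheral} if it is parallel to a boundary
face. Both cell structures have the following property:

\begin{itemize}
\item[$(*)$] Let $c$ be a curve in the boundary of a cell that misses $\partial X$, crosses
at least one edge, and has no returning arcs. Then the exterior angles of the edges it
crosses sum to at least $2\pi$. Equality holds only if $c$ bounds a peripheral disk or, in a
prism, a rectangle that runs from the top to the bottom and joins two different sides.
\end{itemize}

Indeed, $c$ gives a closed walk without backtracking in the dual graph of the cell, and such
a walk contains a simple cycle. For a prism the claim is then immediate. For a convex ideal
polyhedron it is the usual condition on exterior angles~\cite{Rivin}. Since $(*)$ amounts to
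finitely many linear conditions, we may take the angles to be rational multiples of $\pi$,
and find the cell structure by search.

We thicken each face to a \emph{pillow}, bounded by two parallel copies of the face that
share its edges, and shrink the cells accordingly.

\begin{lemma}\label{almost normal}
The surface $S \cap X$ can be isotoped so that it meets the cells in disks, has no returning
arcs in the boundaries of the pillows, and is a product inside the pillows except for at most
$k$ saddles.
\end{lemma}

\begin{proof}
Isotope $I$ to minimize its weight, and then its intersection with the faces. Since $I$ is
incompressible, it has no returning arcs or circles in the faces, and it meets the cells in
disks. We keep $I$ fixed, so each $Y_j$ inherits a decomposition into balls, and
$Y_j \ssm K$ is irreducible. We now treat each $F = F_j$ inside $Y = Y_j$.

By Lemma~\ref{peak}, $F$ has a position $P$ with disks $D$ and $D'$ in different components
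of $\DD^+(P^\circ)$. Take a generic isotopy $P_t$, transverse to $K$, from an embedding in
which $D$ has been shrunk to lie deep inside a cell to one in which $D'$ has. At each time
$P_t$ has at most one tangency with the faces. For each $t$, choose the pillows so thin that
$P_t$ is a product inside them apart from that tangency. Also choose, just inside each cell
of $Y$, a sphere parallel to its boundary.

A \emph{local disk} at time $t$ is a vertex of $\DD^+(P^\circ)$ of one of the following two
kinds. The first is a bridge disk given by an outermost returning arc in the boundary of a
pillow. The second is a compressing disk given by a curve in one of the spheres that is
innermost among the curves essential in $P_t^\circ$, or by an innermost such curve in the
disk cut off by a returning arc. In each case, circles that are inessential in $P_t^\circ$
are eliminated from the interior of the disk by the usual exchange argument. If there is a
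returning arc, or an essential curve in one of the spheres, then there is a local disk.

Any two local disks at time $t$ lie in the same component of $\DD^+(P^\circ)$. They are
disjoint unless they are bridge disks whose arcs share endpoints. If the arcs share one
endpoint then the disks cancel. If they share both, then the disks meet $K$ in the same
subarc, since the components of $K$ are arcs. Their union is then a disk, and pushing it off
$K$ to either side gives two disks that miss both of the corresponding vertices. Either one
of these is a compressing disk for $P^\circ$, or the two bridge disks give the same vertex.

A local disk at time $t$ persists for nearby times $t'$, and we may choose the pillows and
spheres for $t'$ disjoint from those for $t$, except along $K$. So the same reasoning shows
that the component containing the local disks is locally constant in $t$. At the start the
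local disks miss $D$, and at the end they miss $D'$. Therefore there is a time $t$ at which
there is no local disk.

At that time there are no returning arcs, and every curve in the spheres is inessential in
$P_t^\circ$. Compress along all these curves and discard the resulting spheres. The surface
we obtain is isotopic to $P_t$ and has the required form.
\end{proof}

\begin{lemma}\label{special}
With boundedly many exceptions, the disks of $S$ in the cells are peripheral and are not
adjacent to a saddle. Each exceptional disk crosses boundedly many edges.
\end{lemma}

\begin{proof}
Give the exterior angle $\pi/2$ to each corner of a disk that lies in $\partial X$. Define
the \emph{area} of a disk to be the sum of its exterior angles minus $2\pi$. By the
Gauss--Bonnet formula, the total area is $-2\pi\chi(S \cap X)$, up to a bounded error coming
from the saddles. So the total area is bounded.

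Boundedly many disks meet $\partial X$ or are adjacent to a saddle, and each has area at
least $-2\pi$. Every other disk crosses an edge, since $S$ has no sphere components, and so
has non-negative area by $(*)$. The possible areas form a discrete set, and area grows
linearly with the number of edges crossed. Hence only boundedly many disks have positive
area, and they have bounded length.

It remains to count the rectangles of area zero that are not peripheral. They occur only in a
solid torus around an exceptional fiber. If this fiber has order $p$, each prism has $p$
sides, and such a rectangle joins sides $i$ and $j$ with $j \neq i \pm 1$. Follow it through
the tops of successive prisms for as long as we meet rectangles of area zero. One circuit of
the solid torus rotates the sides by a generator of $\mathbb{Z}/p$. So within $p$ circuits we
would reach a rectangle joining sides $i+1$ and $j+1$ in the original prism, and it would
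cross the first one. Thus after boundedly many steps the chain stops at one of the disks
already counted. This bounds the number of these rectangles.
\end{proof}

We call the exceptional disks and the saddles \emph{special}.

\section{Untwisting}\label{untwisting}

The number of peripheral disks cannot be bounded, because $S$ may be twisted along tori. In
this section we show that they do not contribute to the complexity of the pair.

If $X$ is hyperbolic, let $\Theta$ be a component of $\partial X$ and put $U = X$. If $X$ is
Seifert fibered, let $U$ be one of the solid tori, and let $\Theta$ be an annulus of
$U \cap \partial X$. In that case we add the pillows along each vertical annulus to the solid
torus on one side of it. Let $Z$ be the union of the non-special disks parallel to the
boundary faces in $\Theta$.

In a prism with two sides, a rectangle is parallel to both boundary faces. We then assign to
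each boundary face the nearer half of the stack of rectangles. Stacks in consecutive prisms
are matched with a bounded shift. So after declaring boundedly many rectangles in the middle
to be special, this assignment is consistent from one prism to the next.

\begin{lemma}\label{spiral}
There is a product of Dehn twists of $U$ along surfaces parallel to $\Theta$, fixing
$U \cap \partial X$ and the special pieces, after which $Z$ consists of parallel copies of
$\Theta$ and boundedly many other disks.
\end{lemma}

\begin{proof}
Over each boundary face in $\Theta$, number the disks of $Z$ by their distance from $\Theta$.
Call a disk \emph{marked} if it is attached to a special piece, or if a special piece lies
between it and the next disk. Boundedly many disks are marked. When we pass from one boundary
face to a neighboring one, the unmarked disks are matched in an order preserving way, and
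their numbers change by a bounded amount.

Suppose that very many disks lie in components of $Z$ that are not copies of $\Theta$. Then
one of them, $z$, is far from every marked disk, where a step consists of moving to an
attached disk or to a consecutively numbered one. Near $z$ the matchings are translations of
the numbering. So carrying $z$ around loops in $\Theta$ defines a homomorphism
$\sigma\colon \pi_1(\Theta) \to \mathbb{Z}$, which is bounded on a fixed set of generators.
It is non-zero, because $z$ does not lie in a copy of $\Theta$.

It follows that $z$ lies in a product $\Theta \times J$, as long as we like, which meets $S$
in the surface
\[
\{(x,t) \mid t - \ell(x) \in \mathbb{Z}\}.
\]
Here $\ell$ is a multivalued linear function on $\Theta$ with periods $\sigma$. Choose a loop
$v$ with $\sigma(v) \neq 0$. One of the two Dehn twists along $\Theta \times \{pt\}$ in the
direction $v$ lowers the number of disks over each boundary face by $|\sigma(v)|$, and
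changes nothing outside $\Theta \times J$. We repeat this for as long as possible.
\end{proof}

\begin{lemma}\label{bounded block}
The pair $(X, S \cap X)$ has a triangulation with boundedly many simplices whose restriction
to $\partial X$ subdivides the given cell structure.
\end{lemma}

\begin{proof}
Suppose $X$ is hyperbolic. Apply Lemma~\ref{spiral} at each boundary torus. The copies of
$\Theta$ in $Z$ are components of $S$, so there are boundedly many of them. Thus a
homeomorphism fixing $\partial X$ takes $S \cap X$ to a surface made of boundedly many disks
of bounded length and boundedly many saddles. Subdivide the cells along it, and pull the
subdivision back.

Suppose $X$ is Seifert fibered, and let $A$ be one of the vertical annuli between the solid
tori. Since $S$ has no returning arcs, each component of $S \cap A$ crosses the edges in $A$
monotonically. So it is a core circle, a boundary parallel arc of bounded length, or a
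spanning arc. The number of arcs is bounded, because $\partial (S \cap X)$ is. Call $A$
\emph{spanned} if it contains a spanning arc. A spanned annulus contains no core circles.

Apply Lemma~\ref{spiral} in each solid torus $U$ separately. A twist is only needed when a
chain of rectangles winds many times around $U$, and the annuli along the sides of such a
chain are spanned. So the twists fix every annulus that is not spanned.

The copies of $\Theta$ in $Z$ are vertical annuli, and they cut $U$ into \emph{chambers}.
Call a chamber \emph{plain} if it is a product region between two of these annuli and its
interior misses $S$. The other chambers contain a special piece, or meet $\partial X$, or are
the central chamber of $U$. There are boundedly many of them. By Lemmas~\ref{special}
and~\ref{spiral}, each has a bounded triangulation that contains its part of $S$. On the
boundary of the chamber, away from the spanned annuli, we may take this triangulation to
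contain the trace of $\Phi$ and to subdivide the boundary faces.

A spanned annulus lies between two such chambers, and receives a bounded triangulation from
each side. Both triangulations contain a spanning arc of $S$, and both subdivide the given
structure on $\partial A$. Cutting along that arc gives a disk. So after an isotopy
preserving $S$, the two triangulations have a bounded common subdivision. Hence the union
$X''$ of the chambers that are not plain is bounded, together with its part of $S$.

The union $X'$ of the plain chambers is a circle bundle over a surface $B'$. This surface is
the complement in the base orbifold of boundedly many polygons with boundedly many sides, so
its topology is bounded. The surface $S \cap X'$ is vertical, and lies over a $1$-manifold
$c \subset B'$. The arcs of $c$ in the interior of $B'$ end at the boundedly many places
where $S$ enters $X''$, and the closed curves of $c$ come from components of $S$. So $c$ has
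boundedly many components. Therefore $B'$ has a bounded cell structure that contains $c$ and
the corners of the polygons. (The cells may be long in the original coordinates.)

The surface $\Phi \cap X'$ covers $B'$ with bounded degree. Together with the annuli over the
$1$-cells of $B'$, it cuts $X'$ into boundedly many balls. Along $X' \cap X''$, this cell
structure and the triangulation of $X''$ both contain the traces of $\Phi$ and $S$, so they
have a bounded common subdivision. Combining them proves the lemma.
\end{proof}

\section{The algorithms}\label{algorithms}

\begin{proof}[Proof of Theorem~\ref{main}]
Stabilization is unique and adds boundedly many tetrahedra, so we may assume that $\Sigma$ is
unstabilized. Let $S$ be given by Lemma~\ref{untelescope}, and position it as in
Corollary~\ref{blocks}. By Lemma~\ref{bounded block}, each block has a bounded triangulation
that contains its part of $S$ and subdivides a fixed cell structure on its boundary. The
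gluing maps between the blocks are fixed and the curves of $S$ on the tori are bounded, so
these triangulations can be combined after a bounded subdivision. If $N$ is closed and
Seifert fibered, we add the neighborhood of $\varphi$, which meets $S$ in boundedly many
meridian disks. Thus $(N,S)$ is bounded, and by Lemma~\ref{amalgamate} so is $(N,\Sigma)$.
\end{proof}

We use the following algorithms, for which see~\cite{JT, Matveev}. One can find prime
decompositions and essential tori, and recognize torus bundles and compression bodies. One
can decide whether two Haken manifolds with boundary patterns are homeomorphic, and whether
two links are equivalent.

\begin{proof}[Proof of Theorem~\ref{links}]
By Haken's lemma for bridge spheres~\cite{HS}, every bridge sphere for a split link is
obtained by placing plats for its non-split parts side by side. The unknot has a unique
$m$-bridge sphere for each $m$, by Otal~\cite{Otal}. So we may assume that the exterior $N$
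of $L$ is admissible.

There are finitely many ways to distribute $m$ bridges among the components of $L$, and each
gives a system of meridians $\gamma$. Let $n$ be the largest of the corresponding numbers
from Theorem~\ref{main}, with $\chi = 2 - 2m$. List all triangulated manifolds with at most
$n$ tetrahedra, together with a subcomplex. Keep those in which the subcomplex is a planar
splitting surface with $2m$ boundary curves and the boundary of the manifold is a union of
tori, each meeting the surface. Each of these is the exterior of a link in $m$-bridge
position. For each choice of orientation, a plat for it can be found by searching through all
plats and all subdivisions. Finally, keep the plats that represent $L$.

The bridge number of $L$ is the least $m$ for which the list is not empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{genus}]
Suppose $N$ is admissible. To decide whether $N$ has a Heegaard surface of genus $g$, compute
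$n$ from Theorem~\ref{main}, list the triangulated manifolds with at most $n$ tetrahedra that
have such a surface as a subcomplex, and test each for homeomorphism with $N$. We may also
require that all of $\partial N$ lies on one side of the surface. Heegaard genus is additive
under connected sum by Haken's lemma. Applying this to the non-split parts of a link, we can
compute its tunnel number.

For a closed orientable manifold, additivity reduces the problem to the prime case, and
$S^2 \times S^1$ has genus one. If the manifold is irreducible and atoroidal, its genus is
computed by Li's algorithm~\cite{Li}. A torus bundle has genus two if its monodromy is
conjugate in $GL_2(\mathbb{Z})$ to a matrix
$\left(\begin{smallmatrix} r & -1 \\ 1 & 0 \end{smallmatrix}\right)$, and genus three
otherwise~\cite{TO, CoS}. This condition is decidable. Every other prime manifold is
admissible.
\end{proof}

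\end{document}
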